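\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,tipa,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\newtheorem*{maincorollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\yogh}{\textnormal{\textctyogh}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

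\title[Symplectic singularities with reduced tangent cone]{The four-dimensional symplectic singularities with reduced tangent cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berry found a 4-dimensional, isolated, locally simply-connected symplectic singularity whose projective tangent cone, unlike those of the earlier examples, is non-reduced. We determine all 4-dimensional symplectic singularities, isolated or not, whose projective tangent cone is reduced. They are the abelian Coulomb branches, a dihedral family, and thirteen exceptional singularities attached to $D_5$ and $E_6$. Two of the exceptional singularities are isolated and locally simply-connected, and another is a quotient of Berry's singularity. We also show that toric hyper-K\"ahler singularities of dimension at least 6 can have non-reduced projective tangent cone.
\end{abstract}

\maketitle

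\section{Introduction}

The tangent cone has been used to study symplectic singularities since they were defined. Beauville proved that an isolated symplectic singularity with smooth projective tangent cone is the closure of a minimal nilpotent orbit, and he asked for other isolated examples with trivial local fundamental group (\cite{Beauville}).

Many are now known. Bellamy--Bonnaf\'e--Fu--Juteau--Levy--Sommers obtained a 4-dimensional family $\cY(d)$ from the dihedral groups (\cite{BBFJLS}). Namikawa found toric hyper-K\"ahler examples (\cite{NamIsolated}), and Hanany--Kumaran--Liu--Schedler found examples among the Higgs branches of $\mathrm{SU}(2)$ gauge theories (\cite{HKLS}).

Our starting point is the singularity $\yogh$ that Berry found in a partial resolution of $\C^4/G_5$ (\cite{Berry}). His main theorem is that $\yogh$ has non-reduced projective tangent cone, whereas the minimal orbit closures, the $\cY(d)$ and the 4-dimensional toric examples have reduced ones. This raises the question of which singularities have reduced tangent cone. We answer it completely in dimension 4, with no assumption on the singular locus or on the local fundamental group.

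\begin{maintheorem}
A 4-dimensional symplectic singularity has reduced projective tangent cone if and only if it is analytically isomorphic to the vertex of one of the following cones:
\begin{enumerate}
\item[(i)] a Coulomb branch with gauge group $(\C^\times)^2$;
\item[(ii)] a variety $\cY(d,N)$ with $d\ge1$, $N\ge-1$ and $d+2N\ge3$, or a quotient $\cY(d)/\mu_2$ with $d\ge4$;
\item[(iii)] one of thirteen varieties $X(\Delta,I)$, of which six have $\Delta=D_5$ and seven have $\Delta=E_6$.
\end{enumerate}
In these cases the affine tangent cone is reduced and Gorenstein. In every other case the projective tangent cone is non-reduced at the generic point of some component.
\end{maintheorem}

The varieties in (ii) are defined in \S\ref{dihedral}; they include $\cY(d,-1)=\cY(d)$. Those in (iii) are defined in \S\ref{construction}. Exactly four of the latter have isolated singularities:
\begin{center}
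\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}
\hline
singularity & multiplicity & local fundamental group & other description\\ \hline
$X(D_5,4)$ & $10$ & trivial & \\
$X(E_6,5)$ & $12$ & trivial & \\
$X(D_5,5)$ & $12$ & $\Z/3$ & $\cY(5)/\mu_3$\\
$X(E_6,6)$ & $14$ & $\Z/3$ & $\yogh/\mu_3$\\ \hline
\end{tabular}
\end{center}
Thus Berry's list of reduced examples is complete except for exactly two singularities.

\begin{maincorollary}
A 4-dimensional, isolated, locally simply-connected symplectic singularity has reduced projective tangent cone if and only if it is toric hyper-K\"ahler, one of the $\cY(d)$, or one of $X(D_5,4)$ and $X(E_6,5)$. The last two belong to neither family.
\end{maincorollary}

To pass from a germ to a cone we use the recent proof of Kaledin's conjecture by Xu--Zhuang (\cite{XZ}). The exceptional singularities are built from $\C^\times$-bundles over deformations of Kleinian singularities. The idea behind this is not new: it is that of Kaledin's twistor deformations (\cite{KalTwistor}), and is closely related to the quaternion-K\"ahler orbifolds of Galicki--Nitta (\cite{GN}).

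We first prove a criterion for a tangent cone to be reduced. We then construct the varieties $X(\Delta,I)$, compute their tangent cones and the fundamental groups in the table, and show how to recognise them. The classification follows. It rests on the fact that every component of a reduced tangent cone is the closure of a coadjoint orbit. We do not obtain a classification in higher dimensions, but we finish by showing that there even Namikawa's examples can have non-reduced tangent cone.

\section{Algebraic Preliminaries}

\subsection{Conical symplectic varieties}

A \emph{cone} will mean a normal affine variety $X=\Spec R$ with a positive grading and a homogeneous symplectic form $\omega$ of positive degree on $X_{reg}$. We allow rational degrees and normalise by $\deg\omega=2$. Write $0$ for the vertex, $\m$ for its ideal, $\g=\m/\m^2$, and $C=\Spec\gr_\m R\subseteq\g^*$ for the tangent cone. We use the following facts.
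\begin{enumerate}
\item[(F1)] Symplectic singularities are rational and Gorenstein (\cite{Beauville}). They have finitely many symplectic leaves, and are locally the product of a leaf and a transverse symplectic singularity (\cite{KalPoisson}). Each is formally, hence analytically, isomorphic to the vertex of a cone (\cite[Theorem 1.2]{XZ}).
\item[(F2)] If a torus acts by Poisson automorphisms, the fixed locus of any subgroup meets each leaf in a symplectic submanifold. In particular, a homogeneous moment map for the torus takes finitely many values on the fixed locus of the torus, and so vanishes there.
\item[(F3)] A cone with canonical singularities away from $0$ has symplectic singularities. Indeed, the weighted blow-up of $0$ is plt, and its exceptional divisor has positive log discrepancy because $\deg\omega>0$. So $X$ is klt with trivial canonical class, hence rational Gorenstein, and $\omega$ extends to resolutions by \cite{NamExt}.
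\end{enumerate}

Until \S\ref{higher}, all cones other than Kleinian singularities are 4-dimensional. In the rest of this section $X$ has symplectic singularities. When $\{\m,\m\}\subseteq\m$, the space $\g$ is a Lie algebra and $C$ is a Poisson subscheme of $\g^*$.

\begin{lemma}\label{levi}
Suppose that $\{\m,\m\}\subseteq\m$. The grading can be chosen so that $\g=\Lie G\ltimes\n$, where $\n$ is the nilradical of $\g$ and $G$ is a connected reductive group of graded Hamiltonian automorphisms of $X$.
\end{lemma}

\begin{proof}
Let $A$ be the algebraic group of graded Poisson automorphisms. Contraction with the Euler field shows that its infinitesimal action is Hamiltonian, so $\Lie A$ is the degree 2 part $R_2$ of $R$.

Choose a graded Levi subalgebra $\mathfrak s\subseteq\g$. The derivation $\deg-2$ acts on $\mathfrak s$ as $\ad h$, for some $h\in\mathfrak s$ of degree 2. A multiple of $\ad h$ generates a cocharacter of the image of $A$ in $\mathrm{GL}(\g)$. Lift it to $A$, and use the lift to replace $\deg$ by $\deg-\ad h$. On an irreducible graded $\mathfrak s$-submodule of $\g$, the new degree is the average of the old degrees. So the new grading is positive, and $\mathfrak s$ now lies in degree 2.

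Redefine $A$ using the new grading, and let $G$ be a Levi subgroup of $A^\circ$. The homogeneous elements of $\g$ of degree other than 2, and the elements coming from the unipotent radical of $A$, are ad-nilpotent and lie in the radical of $\g$. They therefore lie in $\n$. Since $G$ is reductive and acts faithfully on $\g$, the sum $\g=\Lie G+\n$ is direct.
\end{proof}

\subsection{A criterion for reducedness}

Assume in this subsection that $\{\m,\m\}\subseteq\m$. The Rees valuations of $\m$ are the valuations $\ord_E$, for $E$ an exceptional prime divisor on the normalised blow-up of $\m$. Each such $E$ is finite over a component of $\PP(C)$. Call a component of $C$ \emph{simple} if it arises from some $E$ with $\ord_E(\m)=1$. Every generically reduced component is simple. The next proof adapts a computation with logarithmic forms from \cite{Beauville}.

\begin{lemma}\label{simple}
If $\ord_E(\m)=1$, then $\omega^2$ vanishes to order exactly $1$ along $E$, and the Poisson bracket is generically non-degenerate on the corresponding component of $C$.
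\end{lemma}

\begin{proof}
Choose $x_1,\dots,x_4\in\m$ which are algebraically independent on the component. Then $t=x_1$ and the ratios $x_j/x_1$ are coordinates at a general point of $E$, and the forms $dx_j/x_j$ are a basis of $\Omega^1(\log E)$ there. In the dual basis the Poisson bivector has matrix $(\{x_i,x_j\}/x_ix_j)=t^{-1}P$, with $P$ regular.

On an equivariant resolution, $\omega|_E$ is a holomorphic form of non-zero degree on a projective manifold, so it is zero. Hence $\omega$ has matrix $tQ$, with $Q$ regular. Since $PQ=\pm1$, both $P$ and $Q$ are invertible along $E$. This gives both claims.
\end{proof}

\begin{proposition}\label{criterion}
Let $C_1,\dots,C_r$ be distinct simple components of $C$, with their reduced structures, and let $e=\sum\deg C_i$. Suppose that either
\begin{enumerate}
\item[(a)] $e\ge\dim\operatorname{span}(C_1\cup\dots\cup C_r)-2$, or
\item[(b)] $C$ is generically reduced and the $C_i$ are all of its components.
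\end{enumerate}
Then $C$ is reduced and Gorenstein, $C=\bigcup C_i$, and $\dim\g=e+2$.
\end{proposition}

\begin{proof}
Let $\Gamma$ be the curve germ cut out by three general elements $f_1,f_2,f_3\in\m$. It is reduced and Gorenstein, and its dualising module is generated by $\eta=\omega^2/(df_1\wedge df_2\wedge df_3)$. The $f_j$ cut out $e$ distinct lines on $\bigcup C_i$. Bertini's theorem on the normalised blow-up gives a smooth branch of $\Gamma$ tangent to each of them, and $\eta$ has a pole of order exactly 2 on these branches by Lemma \ref{simple}.

Recall that the dualising module consists of the meromorphic forms $\eta'$ on the normalisation such that $\sum\operatorname{Res}(f\eta')=0$ for all $f\in\cO_\Gamma$ (\cite[Chapter IV]{Serre}). Choose parameters $t_j$ on our $e$ branches. Their tangent vectors satisfy a non-trivial linear relation, say with coefficients $r_j$. In case (a) this follows by counting dimensions. In case (b) there are no other branches, and the residue condition for $\eta$ is such a relation. In either case $e\ge3$, since the lines are distinct.

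Let $\eta'$ equal $r_j\,dt_j/t_j^2$ on these branches and $0$ on any others. It satisfies the residue condition, so $\eta'=f\eta$ with $f\in\cO_\Gamma$. Looking at a branch with $r_j\ne0$ shows that $f$ is a unit. Therefore there are no other branches, and every $r_j$ is non-zero. By duality,
$$\cO_\Gamma=\C\oplus\Bigl\{(h_jt_j)_j: h\in H\Bigr\}\oplus\bigoplus_jt_j^2\,\C\{t_j\},\qquad H=\Bigl\{h\in\C^e:\sum r_jh_j=0\Bigr\}.$$
As $e\ge3$, coordinatewise products of elements of $H$ span $\C^e$. So the last summand is the square of the maximal ideal, and $\Gamma$ has multiplicity $e$ and embedding dimension $e-1$.

Hence $X$ has multiplicity $e$ and embedding dimension $e+2$. Sally proved that a Gorenstein local ring of dimension $n$, multiplicity $e$ and embedding dimension $e+n-2$ has Gorenstein associated graded ring (\cite{Sally}). So $C$ is Gorenstein of degree $\sum\deg C_i$. It follows that $C$ has no further components and is reduced.
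\end{proof}

The curves $\Gamma$ found here are the elliptic $e$-fold points, which also appear in Reid's study of non-normal del Pezzo surfaces (\cite{Reid}).

\subsection{Hamiltonian reduction}\label{reduction}

Suppose that $T=\C^\times$ acts effectively on $X$ by graded automorphisms, with moment map $z\in R_2$. The word \emph{weight} will refer to $T$, and \emph{degree} to the conical grading. Let $X^+$ be the common zero set of the functions of negative weight, and $X^-$ that of the functions of positive weight. Put
$$V=\Spec R^T,\qquad Y=\Spec R^T/(z),\qquad Z=X\setminus X^-,\qquad \overline Y=(Z\cap\{z=0\})/T.$$
Weights of both signs occur in $R$. Otherwise $X^T\cong V$, and $z$ would not vanish on $X^T$, contrary to (F2).

\begin{lemma}\label{kleinian}
Suppose that $X^T=\{0\}$. Then $\{z=0\}$ is normal and irreducible, $T$ acts freely on it outside a curve, and $\dim X^\pm\le2$. The surface $Y$ is a Kleinian singularity (possibly smooth) with a symplectic form of degree $2$. The map $\overline Y\to Y$ is a crepant partial resolution, whose fibre over the origin is $(X^+\setminus0)/T$.
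\end{lemma}

\begin{proof}
Let $W$ be the set of points which are singular or have non-trivial stabiliser. By (F2) it is a finite union of $T$-stable symplectic manifolds of dimension at most 2. The function $z$ is non-constant on the 2-dimensional ones, because $T$ acts non-trivially on them. So $W\cap\{z=0\}$ has dimension at most 1. As $dz\ne0$ outside $W$, the connected Cohen--Macaulay scheme $\{z=0\}$ is normal.

The sets $X^\pm$ flow to $0$ under $T$, so they lie in $\{z=0\}$. They are proper subsets, since a function of non-zero weight cannot be divisible by every power of $z$. The curve $W\cap\{z=0\}$ is $T$-stable and conical, so it lies in $X^+\cup X^-$. Thus $Y\setminus0$ is a smooth symplectic surface, and $Y$ is Kleinian by (F3). Finally, $\overline Y$ is the Proj of the part of $R/(z)$ of non-negative weight. It is normal, projective and birational over $Y$, and symplectic outside a finite set.
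\end{proof}

\section{Constructing and Verifying the Exceptional Singularities}\label{construction}

In this section we define the varieties $X(\Delta,I)$ and check that they have symplectic singularities.

\subsection{Chains}

Let $Y$ be one of the Kleinian singularities
$$p^2=x^4+xs^2\quad(\Delta=D_5,\ \sigma=3),\qquad p^2=x^4+s^3\quad(\Delta=E_6,\ \sigma=4).$$
Here $x,s,p$ have degrees $2\sigma-2$, $2\sigma$, $4\sigma-4$. Identify the exceptional curves of the minimal resolution $\widehat Y$ with the simple roots of $\Delta$. The divisor of $s$ on $Y$ is the sum of two lines, one of which is $L_0=\{s=0,\ p=x^2\}$. Its strict transform, also written $L_0$, meets the exceptional locus transversally in one point. This point lies on a curve $\alpha_1$ at the end of a short arm for $D_5$, and of a long arm for $E_6$.

A \emph{chain} is a possibly empty path $I=(\alpha_1,\dots,\alpha_{\ell-1})$ of distinct nodes of $\Delta$, starting at $\alpha_1$. There are six chains in $D_5$ and seven in $E_6$. A node outside $I$ is a \emph{neighbour} if it is adjacent to $I$; when $I$ is empty, the only neighbour is $\alpha_1$. All other nodes outside $I$ are \emph{remote}. Let $\varpi$ be the fundamental weight of $\alpha_1$, and put
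$$\chi=\ell\varpi-\sum_{i=1}^{\ell-1}(\ell-i)\alpha_i.$$
Then $\chi\cdot\beta>0$ if $\beta$ is a neighbour, and $\chi\cdot\beta=0$ for every other node.

Exactly four chains have no remote nodes. They are determined by $(\Delta,\ell)$, and the values of $\chi$ on their neighbours are
\begin{equation}\label{four}
(D_5,4):\ 2,1;\qquad (E_6,5):\ 2,1;\qquad (D_5,5):\ 3;\qquad (E_6,6):\ 3.
\end{equation}
For these we write $X(\Delta,\ell)$ in place of $X(\Delta,I)$.

\subsection{A family of surfaces}

We use the standard properties of the simultaneous resolution of the subregular Slodowy slice of type $\Delta$ (\cite{Slodowy}). Restricting it to the line spanned by $\chi$ gives a smooth $\C^\times$-equivariant family $z:S\to\C$, with $\deg z=2$ and central fibre $\widehat Y$. It is projective over $V=\Spec\C[S]$, which is a flat deformation of $Y$.

Each weight $\nu$ gives an equivariant line bundle $\cL_\nu$ on $S$ of degree $\nu\cdot\beta$ on the curve $\beta$. It is globally generated when $\nu$ is dominant. Since $H^1(\widehat Y,\cO)=0$, equivariant line bundles with the same degrees are isomorphic as line bundles. Each curve $\beta$ with $\chi\cdot\beta=0$ deforms over the whole line and sweeps out a divisor $E_\beta$. The fibres with $z\neq0$ contain no other complete curves.

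The $\C^\times$-bundle of $\cL_\chi$ has a symplectic form of degree 2, with moment map a multiple of $z$. To see this, let $H$ be the simply-connected group of type $\Delta$, and $B_\chi$ the kernel of $\chi$ on a Borel subgroup. The bundle is then the preimage of the Slodowy slice under the moment map of $T^*(H/B_\chi)$.

Let $S\to\overline S$ be the contraction defined by $\cL_\chi$. It contracts the $E_\beta$ to curves of Kleinian singularities, and $\overline S\to V$ is an isomorphism away from the origin of $V$. Let $q$ be the point of $\overline S$ at which $L_0$ meets the exceptional locus. This is an $A_{\ell-1}$ point of the central fibre which persists in nearby fibres, so $\overline S$ is analytically $(\C^2/\mu_\ell)\times\C$ near $q$.

As $H^1(\widehat Y,\cL_\varpi)=0$, the section defining $L_0$ lifts to a homogeneous section of $\cL_\varpi$. Write $L$ for its divisor on $S$, and for the images of this divisor on $\overline S$ and $V$. Comparing degrees gives
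$$\cL_\chi\cong\cO_S\Bigl(\ell L+\sum(\ell-i)E_{\alpha_i}\Bigr).$$
So $\ell L$ is an ample Cartier divisor on $\overline S$. Near $q$, the divisor $L$ is the image of a coordinate hyperplane. It is disjoint from the singular curves coming from remote nodes.

\subsection{Coordinate algebra}

Define
$$R=\bigoplus_{k\in\Z}H^0(V,\cO(kL))\,y^k,\qquad X=X(\Delta,I)=\Spec R,$$
where $y$ has weight $1$ and degree $\sigma$.

We use the covering involution of $V$, as in Koll\'ar's construction of flops (\cite{Kollar}). After completing the square, $V$ has an equation $p^2=F(x,s,z)$. Let $\iota$ be the involution $p\mapsto-p$. Then $L+\iota L$ is the divisor of a homogeneous polynomial in $x,s,z$ which is congruent to $s$ modulo $z$. Rename this polynomial $s$, and put $w=s/y\in R$. The rule $\iota(y)=w$ extends $\iota$ to an involution of $R$ which preserves degrees and negates weights.

The part of $R$ of non-negative weight is finitely generated because $L$ is ample on $\overline S$. Applying $\iota$, we see that the normal ring $R$ is finitely generated. If $f\ne0$ is homogeneous for both weight and degree, then $f\iota(f)\in\C[x,s,z]$ has degree $2\deg f$. So $\deg f\ge0$, with equality only if $f$ is a unit. As $L$ is not torsion, such units are constant. Thus $R$ is positively graded, with integer degrees.

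\subsection{Symplectic singularity}

\begin{proposition}\label{symplectic}
The variety $X(\Delta,I)$ is a cone with symplectic singularities, and $\{\m,\m\}\subseteq\m$. Its singularity is isolated exactly when $I$ has no remote nodes.
\end{proposition}

\begin{proof}
By ampleness, $Z=X\setminus X^-$ is the relative spectrum of $\bigoplus_k\cO_{\overline S}(kL)$. Over a neighbourhood of $q$ it is $((\C^2\times\C^\times)/\mu_\ell)\times\C$, which is smooth. Away from the $A_{\ell-1}$ curve it is a $\C^\times$-bundle over $\overline S$. So its only singularities are the transverse Kleinian singularities coming from remote nodes. Outside codimension 2 it is an \'etale cover of the $\C^\times$-bundle of $\cL_\chi$. Hence $Z_{reg}$ has a symplectic form of degree 2, which we scale to have moment map $z$.

Since $\ell L$ is Cartier on $V\setminus0$, we have $X^+\cap X^-=\{0\}$, so $X\setminus0=Z\cup\iota Z$. The set $X^+\setminus0\subseteq Z$ lies over the exceptional curves of $\overline S$, so $X^+$ and $X^-=\iota X^+$ have dimension 2. The form therefore extends to $X_{reg}$, and (F3) applies.

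By Lemma \ref{kleinian}, $z$ is a prime element of $R$. If $f$ had degree 1, then $f\iota(f)$ would be a scalar multiple of $z$, which is impossible. So $\m$ lies in degrees at least 2, and $\{\m,\m\}\subseteq\m$.
\end{proof}

\section{Properties of the Exceptional Singularities}

\subsection{Tangent cone}\label{exccone}

We first find coordinates near the $T$-orbit $O\subseteq Z$ over $q$. Near $O$ the set $\Lambda=\{y=z=0\}$ is a smooth surface lying over $L_0$. As $x$ is a coordinate on $L_0$, the function $x|_\Lambda$ vanishes to order exactly $\ell$ along $O$. The Hamiltonian vector fields of $y$ and $z$ are independent and tangent to $\Lambda$, and that of $z$ is tangent to $O$. So that of $y$ is transverse to $O$ in $\Lambda$. Put
$$a=(\ad y)^{\ell-1}x,\qquad c=(\ad y)^\ell x.$$
Then $a|_\Lambda$ vanishes simply along $O$, and $c$ does not vanish on $O$. Thus $z,y,a,c$ are local coordinates. Note that $\ad y$ raises weight by 1 and degree by $\sigma-2$.

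Every weight vector $f\in R$ expands as a series in monomials $z^iy^ja^kc^r$ with $i,j,k\ge0$. The exponent $r$ is determined by $\wt f$, and it is an integer because $O$ has stabiliser $\mu_\ell$.

\begin{proposition}\label{excreduced}
The tangent cone of $X(\Delta,I)$ is reduced and has two components. Moreover, $\g=\C z\ltimes\n$.
\end{proposition}

\begin{proof}
For a weight vector $f$, let $v(f)$ be the least value of $i+j+k+r$ in its expansion. For general $f$, take the minimum over its weight components. If $f$ is homogeneous for weight and degree, each of its monomials satisfies
\begin{align}
\ell(i+j+k+r)&=\wt f+\ell i+(\ell-1)j+k,\label{vone}\\
(2\sigma-2)(i+j+k+r)&=\deg f-(\sigma-2)\wt f+(2\sigma-4)(i+j).\label{vtwo}
\end{align}
By \eqref{vone}, $v$ is a well-defined integer-valued monomial valuation, positive in positive weight. By \eqref{vtwo}, it is positive on the elements of $\m$ of weight at most 0. The functions $z,y,a,c$ have value 1 and algebraically independent initial forms. So $v$ is a Rees valuation with $v(\m)=1$. Let $C_+$ be the corresponding simple component, and let $C_-=\iota C_+$.

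Equation \eqref{vtwo} gives $v(\iota c)>1$, so $C_+\ne C_-$. Neither $x$ nor $w$ vanishes identically on $\Lambda$, so \eqref{vtwo} also gives $v(x)=v(w)=1$. Hence $z,x,y,w$ are non-zero on $C_+$, and by symmetry on $C_-$.

Each of these four elements spans the part of $\g$ with its weight and degree. For $z$ and $x$ this is clear from the equation of $V$. If $f$ has weight 1 and degree $\sigma$, then $fw\equiv\lambda s=\lambda yw$ modulo $z$ for some $\lambda\in\C$. As $z$ is prime, $f-\lambda y\in z\m\subseteq\m^2$. The case of $w$ is symmetric.

The linear spans of $C_+$ and $C_-$ are graded by weight and degree, so they meet in dimension at least 4. An irreducible 4-dimensional affine cone has degree at least the dimension of its span minus 3. Therefore
$$\deg C_++\deg C_-\ge\dim\operatorname{span}(C_+\cup C_-)+4-6,$$
and Proposition \ref{criterion}(a) applies.

Finally, suppose that $f\neq0$ has degree 2 and non-zero weight. Then $f\iota(f)$ has degree 4 and is not divisible by $z$. So it is a non-zero multiple of $x$ plus a multiple of $z^2$. This is impossible, since $x\notin\m^2$. Hence $R_2=\C z$, and the elements of $\g$ of larger degree form a nilpotent ideal.
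\end{proof}

\subsection{Local fundamental group}

\begin{proposition}\label{pione}
The local fundamental group is trivial for $X(D_5,4)$ and $X(E_6,5)$. It is $\Z/3$ for $X(D_5,5)$ and $X(E_6,6)$.
\end{proposition}

\begin{proof}
In the grading $\deg-(\deg c/\ell)\wt$, the coordinates $c,z,a,y$ have degrees
$$0,\qquad 2,\qquad \frac{2\sigma-2}{\ell},\qquad 2-\frac{2\sigma-2}{\ell}.$$
The last three are positive in our four cases. So the expansions above are finite, and $R[c^{-1}]=\C[z,y,a,c^{\pm1}]$. The open set $\{c\ne0\}\cong\C^3\times\C^\times$ has fundamental group $\Z$. It follows that $\pi_1(X\setminus0)=\pi_1(Z)$ is the quotient of $\Z$ by the multiplicities of the components of the divisor of $c$.

For each neighbour $\beta$, choose a homogeneous section $c_\beta$ of the line bundle of the fundamental weight of $\beta$, not vanishing at $L_0\cap\alpha_1$. Its divisor meets the exceptional locus of $\widehat Y$ transversally in a single point of $\beta$. Being $\C^\times$-stable, this divisor is reduced and irreducible. The product $\prod c_\beta^{\chi\cdot\beta}$ is a homogeneous element of $R$ of weight $\ell$ which does not vanish on $O$, so it is a scalar multiple of $c$. The multiplicities are therefore the numbers listed in \eqref{four}.
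\end{proof}

\subsection{Uniqueness}

\begin{proposition}\label{recognition}
Let $X$ and $T$ be as in \S\ref{reduction}, with $X^T=\{0\}$ and $Y$ of type $\Delta=D_5$ or $E_6$. Let $y,w\in R$ be homogeneous of weights $1,-1$, with $yw=s$ on $Y$. Suppose that each of
$$(X^+\cap\{y=0\})\setminus0,\qquad (X^-\cap\{w=0\})\setminus0$$
is a single $T$-orbit in $X_{reg}$, and that the first has stabiliser $\mu_\ell$. Then $X$ is $T$-equivariantly isomorphic to $X(\Delta,I)$, for a chain $I$ with $\ell-1$ nodes.
\end{proposition}

\begin{proof}
On $\overline Y$, the function $y$ is a section of an ample $\mathbb Q$-Cartier divisor. It vanishes at just one point $q$ over the origin, and $q$ is of type $A_{\ell-1}$. So the divisor of $y$ on $Y$ is non-zero. The same holds for $w$, so these two divisors are the two lines $\{s=0\}$. We may assume that $y$ defines $L_0$.

Let $I$ be the set of curves of $\widehat Y$ contracted to $q$. It is of type $A_{\ell-1}$. As $L_0$ passes through $q$, it contains $\alpha_1$ unless it is empty. So $I$ is a chain. Its neighbours meet the preimage of $q$, and so are not contracted. By ampleness every exceptional curve of $\overline Y$ passes through $q$, so the remote nodes are contracted. Thus $\overline Y$ is the central fibre of $\overline S$. By Lemma \ref{kleinian}, $Z\cap\{z=0\}$ is the relative spectrum of $\bigoplus_k\cO_{\overline Y}(kL_0)$.

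Let $M\to Z$ be the minimal resolution of the transverse Kleinian singularities of $Z$, and define $M'$ in the same way from $X(\Delta,I)$. Both are symplectic manifolds on which $z$ is a submersion. Along the singular locus of $Z\cap\{z=0\}$ the action of $T$ is free, because $y\ne0$ there. So both zero levels are identified with
$$M_0=\Spec_{Y_I}\bigoplus_k\cO(kL_0),$$
where $Y_I$ is obtained from $\widehat Y$ by contracting only $I$. After rescaling $\omega$ and $z$, and adding a multiple of the weight to the degree on $X$, this identification respects both gradings and the restrictions of the symplectic forms.

We extend the identification order by order. Suppose that $\phi$ is an equivariant isomorphism modulo $z^j$ which preserves $z$, and that $\phi^*\omega'\equiv\omega$ modulo $(z^j,z^{j-1}dz)$. Over an affine open subset of $Y_I$, smoothness gives a $T$-equivariant extension modulo $z^{j+1}$ which preserves $z$. Since both forms are closed,
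$$\phi^*\omega'-\omega\equiv d(z^j\gamma)\pmod{z^{j+1},\,z^jdz}$$
for a $T$-invariant 1-form $\gamma$ on $M_0$. Since the moment maps agree, $\gamma$ vanishes on the vector field $\partial_T$ generating $T$.

Any other extension differs from this one by $z^ju$, where $u$ is a $T$-invariant vector field on $M_0$. This changes $\gamma$ by the contraction of $u$ with $\omega|_{M_0}$. The kernel of $\omega|_{M_0}$ is spanned by $\partial_T$. So extensions with $\gamma=0$ exist locally, and they form a torsor under $\cO_{Y_I}\partial_T\cong\cO_{Y_I}$. As $H^1(Y_I,\cO)=0$, there is a global one. By reductivity it can be chosen to preserve degrees.

The formal completions of $M$ and $M'$ along $M_0$ are therefore equivariantly isomorphic. Apply the theorem on formal functions to $M/T\to V$. It identifies the functions of weight $k$ on the completion with the $z$-adic completion of the weight $k$ part of $R$. Taking homogeneous elements recovers $R$, and likewise for $X(\Delta,I)$.
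\end{proof}

\subsection{Two quotient singularities}\label{quotients}

We now show that $\yogh/\mu_3\cong X(E_6,6)$. We use Berry's generators $h$, $c_i$, $d_i$ ($|i|\le1$) and $z_i$ ($|i|\le2$), of degrees $2,4,4,6$, and his relations (\cite[\S3.2]{Berry}). The subscripts are the weights of a Hamiltonian action of $T$, whose moment map is a multiple of $h$. The relations show that $\yogh^T=\{0\}$. Let $\zeta\in\mu_3$ act by
$$h\mapsto h,\qquad c_i\mapsto\zeta^{i+1}c_i,\qquad d_i\mapsto\zeta^{i-1}d_i,\qquad z_i\mapsto\zeta^iz_i.$$
This is the product of an element of $T$ with the symmetry of order three in \cite[\S4.1]{Berry}. The function field is generated by $h,c_1,d_1,z_2$. Weights and degrees force $\{c_1,d_1\}\in\C z_2$ and $\{c_1,z_2\}=\{d_1,z_2\}=0$, so the action is symplectic. At a fixed point only $h,c_{-1},d_1,z_0$ can be non-zero, and the relations then give $d_1^3=c_{-1}^3=z_0^2=h^6=0$. So the action is free away from $0$.

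The reduction of $\yogh$ by $T$ is the surface $c_0^3+d_0^3+2z_0^2=0$. Its quotient by $\mu_3$ is of type $E_6$, with $s$ proportional to $c_0d_0\equiv d_1c_{-1}$ modulo $h$. Take $y=d_1$ and $w=c_{-1}$. Then $\yogh^+\cap\{y=0\}$ is the $z_2$-axis and $\yogh^-\cap\{w=0\}$ is the $z_{-2}$-axis. Their images in $\yogh/\mu_3$ have stabiliser $\mu_6$, and Proposition \ref{recognition} applies.

Similarly, $\cY(5)$ has generators $q,e,Q$ of degree 2 and weights $2,0,-2$, and generators $b_j$ ($0\le j\le5$) of degree 3 and weight $5-2j$ (\cite{BBFJLS}). The relations show that $\mu_3\subseteq T$ acts freely away from $0$. The reduction by $T$ has no function of degree 2, only $qQ$ in degree 4, and $b_1b_4\ne0$ in degree 6. So it is of type $D_5$. On $\cY(5)^+$ we have $b_2=0$, and $b_1^2$ is a non-zero multiple of $q^3$. So $b_1$ vanishes there only on the $b_0$-axis, and symmetrically for $b_4$. Proposition \ref{recognition}, applied to $T/\mu_3$ with $y=b_1$ and $w=b_4$, gives $\cY(5)/\mu_3\cong X(D_5,5)$.

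\section{Reduced Projective Tangent Cones in Dimension Four}

We now prove the main theorem. By (F1) we may assume that $X$ is a cone. If $\{\m,\m\}\not\subseteq\m$, then the germ is the product of $\C^2$ and a Kleinian singularity, possibly smooth. Its tangent cone is reduced in type $A$, which falls under (i), and is nowhere reduced in types $D$ and $E$.

So assume that $\{\m,\m\}\subseteq\m$, and write $\g=\Lie G\ltimes\n$ as in Lemma \ref{levi}. Orbits of Hamiltonian torus actions are isotropic, so $G$ has rank at most 2.

Suppose that $C$ is generically reduced. By Proposition \ref{criterion}(b), it is reduced and Gorenstein, and
\begin{equation}\label{embdim}
\dim\g=\deg C+2.
\end{equation}
For a component $C_i$, let $\g_i$ and $\n_i$ be the images of $\g$ and $\n$ in $\C[C_i]$. By Lemma \ref{simple} the bracket on $\C(C_i)$ is non-degenerate. We use this in two ways. First, every Casimir is constant. Second, if two algebraically independent functions commute, then the functions commuting with both are algebraic over them, and so commute with one another.

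In particular $\g_i$ has trivial centre, so it is not nilpotent and $G\ne1$. There remain three cases: $\Lie G=\mathfrak{sl}_2$, $G$ has rank two, or $G=\C^\times$.

\subsection{The dihedral family}\label{dihedral}

Let $S^d$ be the space of binary forms of degree $d$ in $\sx,\sy$, and identify $\mathfrak{sl}_2^*$ with $S^2$. For $u_1,u_2\in S^1$ put $h=\det(u_1,u_2)$. Define subvarieties of $S^2\oplus S^d$ by
$$\cY(d,N)=\overline{\{(u_1u_2,\ h^N(u_1^d+u_2^d)):h\ne0\}},\qquad K_d=\overline{\{(u_1u_2,\ u_1^d)\}}.$$
We write points as $(\xi,b)$. Then $\cY(d,-1)$ is the variety $\cY(d)$ of \cite{BBFJLS}, and the $\cY(1,N)$ are the hypersurfaces of \cite{LNSS}. The group $\mu_2$ acts symplectically on $\cY(d)$ by $b\mapsto-b$, and the action is free away from $0$.

As observed in \cite[\S5.1]{Berry}, $K_d$ is the quotient by $\mu_d$ of the irreducible hypersurface $\{(\xi,u):\operatorname{Res}(\xi,u)=0\}$ in $S^2\oplus S^1$, where $\operatorname{Res}$ is the resultant. So $K_d$ is Cohen--Macaulay. For $d\ge2$ its ideal is generated by the coefficients of the transvectants $(\xi,b)_2$ and $(b,b)_{2j}$, $j\ge1$. The latter span the quadrics defining the rational normal curve. Also $\deg K_d=d+2$, since $\PP(K_d)$ is the birational image of the scroll associated to $\cO(1)^2\oplus\cO(d)$ on $\PP^1$.

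We will need one computation. Let $\epsilon\in\C$, with $\epsilon=0$ unless $d$ and $N$ are even, and consider the points
\begin{equation}\label{param}
(\xi,b)=\bigl(u_1u_2,\ h^N(u_1^d+u_2^d+\epsilon(u_1u_2)^{d/2})\bigr).
\end{equation}
On the Kostant slice $\xi=\sx^2-\delta\sy^2$ we have $u_1=t(\sx+r\sy)$ and $u_2=t^{-1}(\sx-r\sy)$, where $r^2=\delta$. Write $b=(-2)^N\sum\binom dj B_j\sx^{d-j}\sy^j$. Then $B_0=r^N(t^d+t^{-d}+\epsilon)$ and $B_1=r^{N+1}(t^d-t^{-d})$, and we find
\begin{equation}\label{slice}
\delta B_0-B_2=\tfrac{d}{d-1}\,\epsilon r^{N+2}\quad(d\ge2),\qquad
B_1^2-\delta B_0^2+2\epsilon r^{N+2}B_0=(\epsilon^2-4)\delta^{N+1}.
\end{equation}

\begin{lemma}\label{dihedralreduced}
The varieties in \textnormal{(ii)} have symplectic singularities and reduced tangent cones. The singularity of $\cY(d,N)$ is isolated only for $N=-1$.
\end{lemma}

\begin{proof}
On $\cY(d,N)$ we have $(\xi,b)_2=0$, and $(b,b)_{2j}$ is a multiple of $h^{2N+2j}\xi^{d-2j}$. As $h^2$ is the discriminant of $\xi$, this is a polynomial of degree $d+2N\ge3$ in $\xi$. For $d=1$ we have instead $\operatorname{Res}(\xi,b)=\pm h^{2N+2}$. So the tangent cone is a 4-dimensional closed subscheme of $K_d$, and hence equals $K_d$.

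On $\cY(d)$, the product of the $i$th and $j$th normalised coefficients of $b$ depends only on $i+j$, modulo polynomials of degree $d-2$ in $\xi$. So the ring of $\cY(d)/\mu_2$ is generated by $\xi$ and $b^2\in S^{2d}$, and the quadrics of the rational normal curve, evaluated on $b^2$, lie in $\m^{d-1}$. Also $(\xi,b^2)_2$ is a multiple of $\xi^{d-1}$. As $d\ge4$, the tangent cone is $K_{2d}$.

By \cite{BBFJLS}, it remains only to study the singularities of $X=\cY(d,N)$ for $N\ge0$. It is Cohen--Macaulay because its tangent cone is. The locus $\xi=0$ has dimension 2. Away from the origin $X$ is smooth along this locus, since its equations have the same differentials there as those of $K_d$.

By \eqref{slice}, the preimage $\Sigma$ of the Kostant slice is the surface $B_1^2=\delta B_0^2-4\delta^{N+1}$. It is singular, and its singularities are Kleinian. The map $\mathrm{SL}_2\times\Sigma\to\{\xi\ne0\}$ is smooth and surjective. So $X$ is normal, with non-isolated canonical singularities away from $0$.

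Where $h\neq0$, the parametrisation is a free quotient by a finite group preserving the standard symplectic form on $S^1\oplus S^1$. The induced form has moment map $\xi$, and it restricts to a non-zero multiple of $dB_0\wedge d\delta/B_1$ on $\Sigma$. The Kostant slice is a Poisson transversal, so this form is symplectic on all of $X_{reg}$. Now apply (F3).
\end{proof}

\begin{proposition}\label{sltwo}
If $C$ is generically reduced and $\Lie G=\mathfrak{sl}_2$, then $X$ belongs to \textnormal{(ii)}.
\end{proposition}

\begin{proof}
We first find the tangent cone. The centre of $\n_i\ne0$ is an $\mathfrak{sl}_2$-module without invariants, so it contains two algebraically independent functions. Hence $\n_i$ is abelian, and the image of $C_i$ in $\n_i^*$ has dimension 2. Its projectivisation is a curve with a non-trivial $\mathrm{SL}_2$-action, so it is the rational normal curve in $\n_i^*\cong S^{d_i}$. Write points of $C_i$ as $(\xi,u^{d_i})$. The function $\operatorname{Res}(\xi,u)$ is the pairing of $\xi$ with the nilpotent element $u^2$, which annihilates $u$. So its $d_i$th power is a Casimir of positive degree, and must vanish. Thus $C_i=K_{d_i}$. Now \eqref{embdim} gives
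$$2+\sum(d_i+2)=\dim\g\le3+\sum(d_i+1),$$
so there is only one component, $C=K_d$.

Embed $X$ equivariantly in $S^2\oplus S^d$, where $\xi$ is the moment map and $b$ has degree $k$. The brackets between coefficients of $b$ lie in $\m^2$ and have degree $2k-2$. If $k<3$, they vanish for degree reasons. The previous paragraph then applies to $X$ itself and gives $X=K_d$. This contradicts (F2), because the point $(\sx\sy,0)\in K_d$ is fixed by the diagonal torus $T$. So $k\ge3$.

The transvectant $(\xi,b)_2$ lies in $\m^3$ and has degree $k+2$, so it is a polynomial in $\xi$ alone. On the fibre $F=\{\xi=\sx\sy\}$ it is therefore $T$-invariant. This means that on $F$
$$b=b_0\sx^d+b_d\sy^d+\epsilon(\sx\sy)^{d/2},$$
where the last term is absent for odd $d$. The ring $\C[K_d]^G$ is generated by the discriminant of $\xi$, hence so is $R^G$. So $F$ contains exactly one closed $T$-orbit. By (F2) it has no fixed points, so it is a single closed orbit. After rescaling $b$, it is given by $b_0b_d=1$ with $\epsilon$ constant.

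Compose scaling by $e^{\pi i/2}$ with the Weyl element $(\sx,\sy)\mapsto(\sy,-\sx)$. This preserves $F$, multiplies $b_0b_d$ by $e^{\pi i(k+d)}$, and multiplies $\epsilon$ by $e^{\pi i(k+d)/2}$. So $N=(k-d)/2$ is an integer, and it is even if $\epsilon\ne0$. Sweeping out $F$ by $G\times\C^\times$, we see that $X$ is the closure of the set \eqref{param}.

If $N\ge0$, subtracting the polynomial $\epsilon h^N\xi^{d/2}$ from $b$ gives $X\cong\cY(d,N)$. Suppose that $N<0$. The locus $\xi=0$ has dimension at most 2, as this is true on the tangent cone. So the divisor of the discriminant meets the preimage of the Kostant slice, and $\delta$ is not invertible there. Now \eqref{slice} leaves two possibilities. Either $\epsilon=0$ and $N=-1$, so that $X=\cY(d)$, or $\epsilon=\pm2$ and $N=-2$. In the second case $b=(h^{-1}(u_1^{d/2}\pm u_2^{d/2}))^2$, so $X\cong\cY(d/2)/\mu_2$. Here $d/2\ge4$ because $k\ge3$.
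\end{proof}

\subsection{Abelian Coulomb branches}\label{toric}

Let $\xi_1,\dots,\xi_m$ be integral linear forms spanning the dual of $\C^2$. The associated Coulomb branch has a coordinate ring which is free over $\C[\C^2]$ on elements $r^\lambda$, $\lambda\in\Z^2$, with
\begin{equation}\label{bfn}
r^\lambda r^\nu=r^{\lambda+\nu}\prod_i\xi_i^{(|\xi_i(\lambda)|+|\xi_i(\nu)|-|\xi_i(\lambda+\nu)|)/2}
\end{equation}
(\cite[\S4]{BFN}). It is a cone with $\deg r^\lambda=D(\lambda):=\sum|\xi_i(\lambda)|$, and it has symplectic singularities (\cite{Bellamy}). The next lemma is the 4-dimensional case of the proposition in \cite[\S5.2]{Berry}. We give a different proof, because that proposition fails in higher dimensions (see \S\ref{higher}).

\begin{lemma}\label{toricreduced}
The varieties in \textnormal{(i)} have reduced tangent cones.
\end{lemma}

\begin{proof}
If $D(\lambda)=1$ for some $\lambda$, then \eqref{bfn} shows that the variety is the product of $\C^2$ and a surface of type $A$. So assume that $D(\lambda)\ge2$ for $\lambda\ne0$.

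Subdivide each chamber of the lines $\xi_i=0$ in $\mathbb R^2$ along the minimal generators of its semigroup of lattice points. This gives a smooth fan. Let $\phi$ be linear on each of its cones and equal to 1 on each ray generator. We claim that $\psi=D/2-\phi$ is convex. Let $\rho',\rho,\rho''$ be consecutive generators, with $\rho'+\rho''=k\rho$. Then
$$\psi(\rho')+\psi(\rho'')-k\psi(\rho)=k-2+\sum_{\xi_i(\rho)=0}|\xi_i(\rho')|.$$
If $\rho$ is interior to a chamber then $k\ge2$, and otherwise the last sum is positive. So the right side is non-negative when $k\ge1$. When $k\le0$ the left side is non-negative, since $\psi\ge0$ on generators. This proves the claim.

Assign to $gr^\lambda$ the order $\ord_0(g)+\phi(\lambda)$. By \eqref{bfn} and the convexity of $\psi$, this defines a multiplicative filtration. It is the $\m$-adic filtration, because $r^\lambda$ is a product of $\phi(\lambda)$ elements of $\m$. Since $(gr^\lambda)^j=g^jr^{j\lambda}$, no non-zero weight vector of $\gr_\m R$ is nilpotent. The nilradical is spanned by weight vectors, so it is zero.
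\end{proof}

Results like the next one were proved by Bielawski for hyper-K\"ahler manifolds (\cite{Bielawski}), and by Namikawa in the presence of a symplectic resolution (\cite{NamToric}). In dimension 4 there is a short proof without such hypotheses.

\begin{proposition}\label{ranktwo}
If $G$ has rank two, then $X$ belongs to \textnormal{(i)}.
\end{proposition}

\begin{proof}
Let $\mu=(z_1,z_2):X\to\C^2$ be the moment map of a maximal torus $T$. By (F2), outside a closed set of dimension 2 the stabilisers are finite and $\mu$ is a submersion. So all fibres have dimension 2. Let $B$ be the normalisation of $\C^2$ in $\C(X)$. The map $X\to B$ is equidimensional, hence open, and it is surjective by homogeneity. So $B\to\C^2$ is \'etale in codimension 1, and by purity it is an isomorphism. The general fibre of $\mu$ is therefore irreducible, and $\C(X)^T=\C(z_1,z_2)$.

Choose homogeneous rational functions $f_1,f_2$ whose weights are the standard basis of $\Z^2$, and put $f^\lambda=f_1^{\lambda_1}f_2^{\lambda_2}$. Every $T$-stable prime divisor $E$ lies over a curve $H\subseteq\C^2$ and has multiplicity 1 in $\mu^*H$. So for $g\in\C(z_1,z_2)$, the function $gf^\lambda$ is regular exactly when
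$$\ord_Hg\ge\psi_H(\lambda):=\max_{E\text{ over }H}(-\ord_Ef^\lambda)\qquad\text{for all }H.$$

With the appropriate sign, $\omega\pm\sum dz_i\wedge df_i/f_i$ is the pull-back of a rational form on $\C^2$. Taking residues shows that $\sum\ord_E(f_i)\,dz_i|_H$ is the same for all $E$ over $H$. So for $E,E'$ over $H$, the linear form $\lambda\mapsto\ord_Ef^\lambda-\ord_{E'}f^\lambda$ is constant on $H$. If this form is non-zero, then $H$ is conical, and so $H$ is its kernel.

Hence $\psi_H$ is the sum of a linear function and $\max(0,\xi_H)$, where $\xi_H$ is either zero or an integral linear form defining $H$. Multiplying the $f_i$ by elements of $\C(z_1,z_2)$ removes the linear functions. The elements $r^\lambda=f^\lambda\prod_{\xi_H\neq0}\xi_H^{\max(0,\xi_H(\lambda))}$ then form a basis of $R$ over $\C[z_1,z_2]$, and they satisfy \eqref{bfn}. The $\xi_H$ span because $R$ has no non-constant units.
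\end{proof}

\subsection{The exceptional case}

\begin{proposition}\label{rankone}
If $C$ is generically reduced and $G=T=\C^\times$, then $X\cong X(\Delta,I)$ for some chain $I$, and $X$ has multiplicity $2\ell+2$.
\end{proposition}

\begin{proof}
Here $\g=\C z\ltimes\n$. All elements chosen below are homogeneous for weight and degree.

\emph{Step 1: the components.} We follow the proof of Kirillov's lemma on nilpotent Lie algebras. Let $c\ne0$ be central in $\n_i$. It is not a Casimir, so $\wt c\ne0$. Suppose that $f\in\C(C_i)$ is a weight vector which commutes with $\n_i$ and is homogeneous of degree one for the scalar action on $\g^*$. Then $f^{\wt c}/c^{\wt f}$ is a Casimir, and it follows that $f\in\C c$. In particular $\C c$ is the whole centre of $\n_i$.

The algebra $\n_i$ contains three algebraically independent functions, so it is not abelian. Choose $a\notin\C c$ with $\{\n_i,a\}=\C c$, and $y$ with $\{y,a\}=c$. The centraliser $\n'$ of $a$ is an ideal of $\n_i$ complementary to $\C y$. Its elements commute with $a$ and $c$, so it is abelian. The operator $\ad y$ is nilpotent on $\n'$, and acts on functions of $a,c$ as $c\,\partial/\partial a$. Integrating repeatedly, and using the previous paragraph for the constants of integration, we find that $\n'$ has a basis
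$$a_j=a^{m-j}c^{\,j+1-m}\quad(0\le j\le m),\qquad\text{with }\{y,a_j\}=(m-j)a_{j+1},$$
for some $m=m_i\ge1$. So $C_i$ is the product of the $(z,y)$-plane with the cone over a rational normal curve of degree $m_i$.

\emph{Step 2: how the components meet.} A point of $C_i$ with $c\ne0$ has a 4-dimensional coadjoint orbit, so it lies on no other component. The set $C_i\cap\{c=0\}$ is a 3-dimensional linear space with coordinates $z,y,a_0$. As $C$ is Cohen--Macaulay, it is connected in codimension 1. So these linear spaces all coincide; call the common space $P$. By \eqref{embdim} there are $r\ge2$ components, and $P$ is their intersection.

Let $z,u,u'$ be coordinates on $P$. On each component, $y$ and $a_0$ have the weights and degrees of $u$ and $u'$ in some order. So every weight of $\g$ is a non-negative integral combination of $\wt u$ and $\wt u'$. Both signs occur, so we may assume that $\wt u>0>\wt u'$. It follows that $C^T$ is the $z$-axis. Since $z$ vanishes on $X^T$, we get $X^T=\{0\}$, and Lemma \ref{kleinian} applies.

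\emph{Step 3: a symmetry.} Suppose that $Y$ is smooth or of type $A$. Then some function of degree 2 on $Y$ generates a non-trivial Hamiltonian $\C^\times$-action. Lift it to $R^T$, and subtract a multiple of $z$ so that its class lies in $\n$. The lift then acts nilpotently on $\g$, hence on each graded piece of $R$. This is a contradiction, so $Y$ is of type $D$ or $E$.

Thus $V$ is a double cover of $\C^3$, and the covering involution acts as $-1$ on its class group. Outside codimension 2, the map $X\to V$ is a principal $T$-bundle. So $R=\bigoplus_kH^0(V,\cO(kL))$ for some Weil divisor $L$, and the involution lifts to an automorphism $\iota$ of $R$ which negates weights. It fixes $X^T=\{0\}$, so it acts on $C$ and preserves $P$. As $T$ acts effectively, we get $\wt u=1$ and $\wt u'=-1$.

Call $C_i$ positive or negative according as its coordinate $y$ has weight $+1$ or $-1$. Then $\wt a_j=\pm(j-1)$, and $m_i\ge2$ because $\wt c\neq0$. The automorphism $\iota$ exchanges the positive and negative components, so $r$ is even.

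\emph{Step 4: the type of $Y$.} Since $C$ is reduced, $\g$ embeds in the fibre product of the $\g_i$ over $P^*$. This fibre product has dimension $3+\sum m_i$, which is $\dim\g+1$ by \eqref{embdim}. The 1-dimensional quotient is preserved by $\iota$, so it has weight 0. Hence the kernel of $\g\to P^*$ has dimension $r-1$ in weight 0.

Put $2\sigma=\deg u+\deg u'$. These $r-1$ generators have degree $\deg a_1=2\sigma-2$, and they give linearly independent functions on $Y$. So $\sigma\ge3$. Add a multiple of the weight to the degree so that $\deg u=\deg u'=\sigma$. Then $\deg a_j=\sigma+j(\sigma-2)$, and the grading is still positive.

Let $y,w\in R$ be lifts of $u,u'$. In positive degrees up to $2\sigma$, the ring $\C[Y]$ is spanned by the $r-1$ generators above and by $yw$. The latter is non-zero because $z$ is prime. The degrees of the generators of the Kleinian singularities are
$$D_n:\ 4,\,2n-4,\,2n-2;\qquad E_6:\ 6,8,12;\qquad E_7:\ 8,12,18;\qquad E_8:\ 12,20,30.$$
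As $r-1$ is odd, we conclude that $r=2$ and that $Y$ is of type $D_5$ or $E_6$. After rescaling, $yw=s$ on $Y$. The two components $C_+$ and $C_-$ have the same degree $m$.

\emph{Step 5: the special orbits.} On the tangent cone of $X^+\cap\{y=0\}$, the function $y$ and all coordinates of weight at most 0 vanish. By Step 1, this leaves only the $c$-axis of $C_+$. At the corresponding point the blow-up of $X$ is smooth, with coordinates $c$, $z/c$, $y/c$, $a/c$, where we have lifted $a$ and $c$ to $R$.

The strict transform of $X^+\cap\{y=0\}$ lies in the surface $z/c=y/c=0$. It is stable under both gradings and meets the exceptional divisor only at this point. The coordinates $c$ and $a/c$ on the surface have weights and degrees
$$(m-1,\ \sigma+m(\sigma-2))\qquad\text{and}\qquad(-1,\ 2-\sigma),$$
which are linearly independent. So the strict transform is contained in the curve $z/c=y/c=a/c=0$. Conversely, this curve maps into $X^+$ because its parameter $c$ has positive weight. Thus $(X^+\cap\{y=0\})\setminus0$ is a single orbit in $X_{reg}$, with stabiliser $\mu_{m-1}$.

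The same argument applies to $X^-$ and $w$. Proposition \ref{recognition} now gives $X\cong X(\Delta,I)$ with $\ell=m-1$, and the multiplicity of $X$ is $2m$.
\end{proof}

\subsection{Completion of the proof}

Propositions \ref{sltwo}, \ref{ranktwo} and \ref{rankone} show that a singularity with generically reduced tangent cone is on the list. Conversely, Proposition \ref{excreduced} and Lemmas \ref{dihedralreduced} and \ref{toricreduced} show that every variety on the list has reduced tangent cone. This cone is Gorenstein by Proposition \ref{criterion}, or because it is a hypersurface when there is a smooth factor. This proves the theorem.

Proposition \ref{rankone} applies to each $X(\Delta,I)$, and $\ell$ is the largest order of a stabiliser of $T$ on $X\setminus0$. This gives the multiplicities in the table. Its other entries come from Proposition \ref{pione} and \S\ref{quotients}.

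For the corollary, first consider (i). If the $\xi_i$ generate the lattice of integral forms, the Coulomb branch is a toric hyper-K\"ahler variety (see \cite[\S5.2]{Berry}). Otherwise, allowing all $\lambda$ on which the $\xi_i$ are integral gives a non-trivial cover which is \'etale in codimension 1. In (ii), the only isolated and locally simply-connected members are the $\cY(d)$. In (iii) they are $X(D_5,4)$ and $X(E_6,5)$.

Finally, the symplectic form on a germ is unique up to automorphism (\cite{XZ}), so the Lie algebra $\g$ is an invariant of the germ. Its nilradical has codimension 1 in (iii), and codimension at least 2 for the isolated singularities in (i) and (ii). So the two exceptional singularities belong to neither family. \qed

\begin{remark}
Step 4 above gives the degrees of a minimal set of generators. For $X(D_5,4)$ there is one generator in each of the degrees $2,4$, and there are two in each of $3,5,6,7,8$. For $X(E_6,5)$ there is one in each of the degrees $2,6$, and there are two in each of $4,8,10,12,14,16$.
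\end{remark}

\section{Higher Dimensions}\label{higher}

\subsection{Non-reduced toric examples}

It is stated in \cite[\S5.2]{Berry} that abelian Coulomb branches of any dimension have reduced projective tangent cone. The main theorem of that paper needs only dimension 4, where Lemma \ref{toricreduced} confirms the statement. In larger dimensions it fails, even for isolated singularities.

\begin{proposition}
For each $n\ge3$ there are infinitely many isolated, locally simply-connected, toric hyper-K\"ahler singularities of dimension $2n$ whose projective tangent cone is not generically reduced.
\end{proposition}

\begin{proof}
Choose pairwise coprime positive integers $a_0,\dots,a_n$ with $a_0=14$ and $(a_1,a_2,a_3)\equiv(1,9,11)$ modulo $14$. Let $X$ be the Hamiltonian reduction of $\C^{2n+2}$ by $\C^\times$, where the coordinates $x_i,y_i$ have weights $a_i,-a_i$. By \cite[Proposition 1]{NamIsolated}, $X$ is an isolated, locally simply-connected symplectic singularity, and different sets of weights give different singularities.

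The monomial $x_1^ix_2^jx_3^k$ becomes invariant after multiplication by a power of $y_0$ exactly when $14$ divides $i+9j+11k$. Write $[i,j,k]$ for the resulting function. The condition forces $i+j+k$ to be even and different from 2. Consider the arc $x_1=x_2=x_3=t$, $y_0=1$, with all other coordinates zero. Along it every element of $\m$ vanishes to order at least 4, and $f=[2,2,2]$ vanishes to order 6. So $f$ is not integral over $\m^2$.

On the other hand, $f^2=[3,0,1]\,[1,3,0]\,[0,1,3]\in\m^3$. If the tangent cone were generically reduced, every Rees valuation $v$ would have $v(\m)=1$. The integer $v(f)\ge3/2$ would then be at least 2 for every such $v$. So $f$ would be integral over $\m^2$, a contradiction.
\end{proof}

\end{document}
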